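\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem*{corollary}{Corollary}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{Reflectionless measures for the Newtonian kernel: singular set, optimal regularity and a sharp Liouville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study positive measures in $\Rd$, $d\ge3$, on which the gradient of their Newtonian potential vanishes in the weak sense. We assume only that, locally, the mass of a ball of radius $r$ is $O(r^{d-1-\gamma})$, for a dimensional constant $\gamma>0$. We show that the support has locally finite area and is a real analytic hypersurface outside a closed set of dimension at most $d-2$, and that the square of the modulus of the field is locally Lipschitz and subharmonic. A non-zero measure of this kind in the whole space, whose mass in the ball of radius $R$ is $o(R^{d-1/2})$, is a multiple of surface measure on a hyperplane. The dimension $d-2$, the Lipschitz regularity and the exponent $d-1/2$ are best possible.
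\end{abstract}

\section{Introduction}

Cuf\'{\i} and Verdera \cite{CV} determined the points at which the Newtonian potential of a measure has a gradient in the capacity sense, and applied their differentiability theorems to a measure whose potential is constant on its support. A companion problem, raised for the Cauchy transform in \cite{TV}, is to describe the measures on which the gradient of the potential vanishes. These are called reflectionless. They appear as blow-ups of measures with bounded Riesz transform, and Jaye and Nazarov \cite{JN1,JN2} have shown that several problems of non-doubling Calder\'on--Zygmund theory reduce to their classification. Here we describe them, locally and globally, for the Newtonian kernel.

Let $d\ge3$ and let $\Phi(x)=c_d|x|^{2-d}$ satisfy $-\Delta\Phi=\delta_0$. For $v\in\Rd$ set
$$
T(v)=v\otimes v-\tfrac12|v|^2 I .
$$

\begin{defi}
A function $u$ on an open set $\Omega\subset\Rd$ is stationary if it is superharmonic, belongs to $W^{1,2}_{\rm loc}(\Omega)$ and satisfies $\dv T(\nabla u)=0$ in the sense of distributions. We denote by $\mu=-\Delta u$ its Riesz measure.
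\end{defi}

The meaning of the definition is as follows. Let $X$ be a test vector field and write $u=\Phi*\sigma+h$, where $\sigma\ge0$ has compact support and finite energy and $h$ is harmonic near $\supp X$. Then
\begin{equation}\label{force}
\int T(\nabla u):DX=\int X\cdot\nabla h\,d\sigma+\frac12\iint (X(x)-X(y))\cdot\nabla\Phi(x-y)\,d\sigma(x)\,d\sigma(y).
\end{equation}
The right hand side is the usual weak form of $\int X\cdot\nabla u\,d\mu$. Thus $u$ is stationary when no force acts on the charge $\mu$.

Since $T(-v)=T(v)$, the function $c-|h|$ is stationary for every harmonic $h$. Two examples of another type, with $\zeta=x_1+ix_2$, are
\begin{equation}\label{examples}
u=\operatorname{Re}\zeta^{3/2}\quad(|\arg\zeta|\le\pi),\qquad u=-|\operatorname{Re}\zeta^{3/2}| .
\end{equation}
Their Riesz measures have density $3|\zeta|^{1/2}$ on one and on three half-hyperplanes, respectively.

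We say that $\mu$ satisfies $(G_\gamma)$ if for each compact $K\subset\Omega$ there is $C_K$ such that
$$
\mu(B(x,r))\le C_K\,r^{d-1-\gamma},\qquad x\in K,\quad 0<r<1/C_K .
$$
For $\gamma=0$ this is the growth condition of Calder\'on--Zygmund theory. For $\gamma>0$ it allows measures of dimension less than $d-1$.

\begin{theorem}\label{teo1}
There exists $\gamma=\gamma(d)>0$ with the following property. Let $u$ be a non-constant stationary function in a domain $\Omega\subset\Rd$ whose Riesz measure satisfies $(G_\gamma)$. Then
\begin{enumerate}
\item[(i)] $\nabla u\otimes\nabla u$ has a locally Lipschitz representative, and the continuous representative of $|\nabla u|$ is subharmonic.
\item[(ii)] The set $Z=\{|\nabla u|=0\}$ has Hausdorff dimension at most $d-2$.
\item[(iii)] $\Gamma=\supp\mu\setminus Z$ is a real analytic hypersurface. Near each of its points $u=c-|h|$, where $h$ is harmonic and $\nabla h\ne0$.
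\item[(iv)] $\supp\mu$ has locally finite $H^{d-1}$ measure and $\mu=2|\nabla u|\,H^{d-1}|_\Gamma$.
\end{enumerate}
\end{theorem}

The examples \eqref{examples} show that (i) and (ii) are sharp. The description is also complete. Indeed, a locally Lipschitz function which is locally of the form $h$ or $c-|h|$ outside a closed set of zero $H^{d-1}$ measure is stationary, because such a set can be cut off by functions of small $W^{1,1}$ norm.

We turn to measures in the whole space. If $\int_{|y|>1}|y|^{-d}\,d\mu(y)<\infty$, set
\begin{equation}\label{potential}
u_\mu(x)=\int\Big(\Phi(x-y)-\chi_{\{|y|>1\}}\big(\Phi(y)-x\cdot\nabla\Phi(y)\big)\Big)\,d\mu(y).
\end{equation}
We call $\mu$ \emph{reflectionless} if $u_\mu+b\cdot x$ is stationary in $\Rd$ for some $b\in\Rd$. By \eqref{force} this means that the Riesz transform of $\mu$ is weakly constant on $\mu$, which is the definition used in \cite{JN1,JNRT}.

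\begin{theorem}\label{teo2}
Let $\mu\ne0$ be a reflectionless measure in $\Rd$ satisfying $(G_\gamma)$, with $\gamma$ as in Theorem \ref{teo1}. If
\begin{equation}\label{growth}
\mu(B(0,R))=o(R^{d-1/2}),\qquad R\to\infty,
\end{equation}
then $\mu$ is a constant multiple of $H^{d-1}$ on a hyperplane.
\end{theorem}

One cannot replace $o$ by $O$ in \eqref{growth}, again by \eqref{examples}.

In the plane, stationarity says that $(\partial u/\partial z)^2$ is holomorphic, and the support consists of trajectories of a quadratic differential. See \cite{MR} for critical measures and \cite{SS,R} for limiting vorticities of the Ginzburg--Landau equation. In higher dimensions Jaye and Nazarov asked whether Ahlfors regular reflectionless measures are flat. The question, and its version for measures with $\mu(B(x,r))\le Cr^{d-1}$, is discussed in \cite{T} and \cite{CLL}. The latter paper proves flatness under additional assumptions of finite energy or of flatness outside a bounded set. Theorem~\ref{teo2} contains the codimension one case and finds the exact rate of growth at which flatness fails.

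If $u$ is assumed to be constant on $\supp\mu$, conclusions like (ii) and (iii) belong to the theory of harmonic maps into trees and of segregated states \cite{GS,CL,TT}, which is based on the frequency function of $u$. Without that assumption the frequency formula for $u$ is not available. We prove instead that $\pm\nabla u$ is a continuous two-valued harmonic field, that is, a $\mathbb{Z}/2$ harmonic $1$-form in the sense of Taubes \cite{Ta}, and we use the frequency of the field. Three tools are borrowed: the collapse lemma of \cite{JN1}, Almgren's frequency function as adapted to two-valued forms in \cite{Ta}, and Federer's dimension reduction \cite{F}.

The constant $\gamma$ comes from a compactness argument, and we do not know whether finite energy alone suffices in Theorem \ref{teo1}. The proofs use both the positivity of $\mu$ and the harmonicity of the kernel. They do not reach the Riesz kernels of higher codimension considered in \cite{JN2}.

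Section 2 contains preliminary material. In section 3 we study a Lipschitz stationary function near the points where its field does not vanish. Theorem \ref{teo1} is proved for Lipschitz functions in section 4 and in general in section 5. Section 6 deals with Theorem \ref{teo2}, and section 7 with an application to differentiability and principal values.

The letters $C$ and $c$ denote positive constants that may change from line to line. The ball $LB$ is concentric with $B$ and has $L$ times its radius, $f_B$ is the mean of $f$ on $B$, and $H^t$ is Hausdorff measure.

\section{Background facts}

\subsection{Three quantities attached to a ball.}
Write $v=\nabla u$ and $Q=v\otimes v$, so that $T=Q-\frac12(\tr Q)I$ is a linear function of $Q$. For a ball $B$ and a unit vector $e$ set
$$
A(B)=\big((|v|^2)_B\big)^{1/2},\qquad \osc(B)=(|Q-Q_B|)_B,\qquad N_e(B)=\big(1-(v\cdot e)^2\big)_B,
$$
and $N(B)=\min_eN_e(B)$. We use $N$ only when $|v|\le1$. In that case $|Q-e\otimes e|^2\le2(1-(v\cdot e)^2)$, and so
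\begin{equation}\label{Nosc}
\osc(B)\le2\sqrt{2N(B)},\qquad A(B)^2\ge1-N(B).
\end{equation}

If $B$ has radius $r$, testing $-\Delta u=\mu$ with a cut-off gives $\mu(\frac12B)\le CA(B)r^{d-1}$. Conversely, if $(G_\gamma)$ holds and $0<\gamma<1$, then
\begin{equation}\label{morrey}
A(B)\le Cr^{-\gamma}
\end{equation}
for the balls inside a fixed compact set. Indeed, $\mu|_{2B}$ has energy at most $Cr^{d-2\gamma}$, and the gradient of $u-\Phi*(\mu|_{2B})$ is bounded on $B$ by $C+C\sum_{j\ge0}(2^jr)^{-\gamma}$.

\subsection{The force identity.}
For smooth $\sigma$, formula \eqref{force} follows from $\dv T(\nabla u)=\Delta u\,\nabla u$. In general one mollifies $\sigma$ with a radial kernel. The gradients of the potentials converge in $L^2$. The integrand of the double integral is bounded by $C\Phi(x-y)$, and so are its mollifications, since $\Phi$ is superharmonic. Hence dominated convergence applies.

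\subsection{Flat functions.}
Suppose that $Q=p\otimes p$ is constant in a ball or in $\Rd$. Then $u$ is a concave function of $p\cdot x$ with gradient $\pm p$, so that $u=c\pm p\cdot x$ or $u=c-|p\cdot x-b|$. We call these functions \emph{flat}.

\subsection{Compactness and collapse.}

\begin{lemma}\label{compact}
Let $u_k$ be stationary in open sets which exhaust a domain $U$. Assume that $A_k(B(x,r))\le C_Kr^{-1/2}$ for $x$ in each compact $K\subset U$, $r<1/C_K$ and $k$ large. Then, after subtracting constants, a subsequence converges locally uniformly and in $W^{1,2}_{\rm loc}(U)$ to a stationary function $u$.
\end{lemma}

\begin{proof}
By Morrey's lemma the $u_k$ are locally bounded in $C^{1/2}$ modulo constants. So a subsequence converges locally uniformly, and weakly in $W^{1,2}_{\rm loc}$, to a superharmonic $u$. The measures $\mu_k$ are locally bounded. For $w=u_k-u$ and a test function $\varphi$,
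$$
\int\varphi|\nabla w|^2=\int\varphi w\,d(\mu_k-\mu)-\int w\nabla\varphi\cdot\nabla w\longrightarrow0 .
$$
Hence $T(\nabla u_k)\to T(\nabla u)$ in $L^1_{\rm loc}$.
\end{proof}

The next statement is a local version of the collapse lemma of \cite{JN1}.

\begin{lemma}\label{collapse}
Let $u_k\to u$ as in Lemma \ref{compact}. If $u$ is harmonic near $x_0$ and $\nabla u(x_0)\ne0$, then the $u_k$ are harmonic in a fixed neighborhood of $x_0$ for $k$ large.
\end{lemma}

\begin{proof}
Choose $B=B(x_0,3r)$, a unit vector $e$ and $a>0$ so that $u$ is harmonic near $\overline B$ and $\partial_eu\ge3a$ there. Then $m=\mu_k(B)\to0$. Since $\mu_k(B(y,\rho))\le C\rho^{d-3/2}$, every measure $\sigma\le\mu_k|_B$ satisfies
\begin{equation}\label{suppot}
\Phi*\sigma\le C\inf_{\rho}\big(\rho^{1/2}+\|\sigma\|\rho^{2-d}\big)\le C\|\sigma\|^{\kappa},\qquad \kappa=\frac1{2d-3}.
\end{equation}
Thus the harmonic functions $u_k-\Phi*(\mu_k|_B)$ converge uniformly to $u$ on $B$. For $k$ large their derivative in the direction $e$ is at least $2a$ on $B(x_0,2r)$.

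Fix $x\in B(x_0,r)$ and set $B_j=B(x,4^{-j}r)$, $m_j=\mu_k(B_j)$. Apply \eqref{force} with $\sigma=\mu_k|_{B_j}$ and $X=\varphi e$, where $\varphi\ge0$ is supported in $\frac12B_j$, equals $1$ on $B_{j+1}$ and satisfies $|\nabla\varphi|\le C4^j$. Using \eqref{suppot} we get
$$
\Big(2a-Cm-C\sum_{i=0}^{j-1}4^{i(d-1)}m_i\Big)\,m_{j+1}\le C\,4^jm_j^{1+\kappa}.
$$
Since $2d\kappa\ge1$, induction gives $m_j\le4^{-2dj}m$ for all $j$, provided $m$ is small enough. Hence $\mu_k(B(x,\rho))=o(\rho^d)$ at every $x\in B(x_0,r)$, and so $\mu_k(B(x_0,r))=0$.
\end{proof}

\section{The points where the field does not vanish}

Call a point \emph{regular} if in a neighborhood of it either $u=h$ or $u=c-|h|$, with $h$ harmonic and $\nabla h\ne0$. The goal of this section is Lemma \ref{allpoints}.

\subsection{Decay of the oscillation.}
Given $\varepsilon>0$ and a ball $B$ of radius $r$, let $\kappa(B)$ be the supremum of $\osc(B')$ over the balls $B'\subset B$ of radius $r'\ge\varepsilon r$. We say that $B$ is \emph{good} if $A(B)>0$,
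$$
\kappa(B)\le\varepsilon A(B)^2,\qquad\text{and}\qquad A(B')\le2(r/r')^{1/2}A(B)\quad\text{for all }B'\subset B .
$$

\begin{lemma}\label{step}
There are $\theta,\varepsilon\in(0,1/2)$, depending only on $d$, such that $\osc(\theta B)\le\frac12\kappa(B)$ whenever $u$ is stationary in the good ball $B$.
\end{lemma}

\begin{proof}
Fix $\theta$, to be chosen at the end, and suppose that there are counterexamples $u_k$ with $\varepsilon=1/k$. Normalize so that $B=B(0,1)$ and $A_k(B)=1$. Then $0<\kappa_k\to0$, where $\kappa_k=\kappa(B)$ for $u_k$. Since $Q_k$ takes values of the form $p\otimes p$, there are vectors $p_k$ such that
$$
q_k=\frac{Q_k-p_k\otimes p_k}{\kappa_k}\qquad\text{satisfies}\qquad (|q_k|)_B\le2 .
$$
We may assume that $p_k\to e_d$ and, by Lemma \ref{compact}, that $u_k\to u$. The limit is flat. So $\nabla u=s\,e_d$, where $s=\pm1$ is locally constant off a hyperplane $P=\{x_d=b\}$.

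By Lemma \ref{collapse}, on compact subsets of $B\setminus P$ the $u_k$ are eventually harmonic and $sv_k\to e_d$ uniformly. There $w_k=(sv_k-p_k)/\kappa_k$ is the gradient of a harmonic function and $|w_k|\le|q_k|$. Along a subsequence, $w_k\to w$ and
$$
q_k\to q=e_d\otimes w+w\otimes e_d
$$
locally uniformly in $B\setminus P$. Moreover $\int_B|w|\le C$.

No mass is lost near $P$. If $B'$ has center in $\frac34B$ and radius $\delta\in[1/k,1/8]$, comparison of the means on the successive doubles of $B'$ gives $(|q_k|)_{B'}\le C\log(1/\delta)$. Hence the integral of $|q_k|$ over $\frac34B\cap\{|x_d-b|<\delta\}$ is at most $C\delta\log(1/\delta)$. Therefore $q_k\to q$ in $L^1(\frac34B)$.

Stationarity now yields $\dv(q-\frac12(\tr q)I)=0$ in $\frac34B$, that is,
$$
\dv w=0,\qquad \partial_dw=\nabla w_d .
$$
The distributions $\partial_iw_j-\partial_jw_i$ are thus independent of $x_d$. They vanish off $P$, so they vanish identically. Hence $w$ is harmonic in $\frac34B$, and the mean oscillation of $q$ on $\theta B$ is at most $C\theta$, with $C=C(d)$. This is a contradiction if $C\theta<1/2$.
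\end{proof}

From now on $\theta$ and $\varepsilon$ are fixed. If $B$ has radius $r$ and $L\ge1$, let $\mathcal F(B,L)$ be the family of balls $B'\subset LB$ of radius at least $r/L$.

\begin{lemma}\label{iterate}
There is $\alpha=\alpha(d)\in(0,1)$ such that, if $u$ is stationary in $LB$ and all balls of $\mathcal F(B,L)$ are good, then
$$
\osc(B)\le CL^{-\alpha}\sup_{\mathcal F(B,L)}\osc .
$$
\end{lemma}

\begin{proof}
Let $\omega(t)$ be the supremum of $\osc$ on $\mathcal F(B,t)$ and $K=1/(\theta\varepsilon)$. Apply Lemma~\ref{step} to $\theta^{-1}B'$ for each $B'\in\mathcal F(B,t)$. This gives $\omega(t)\le\frac12\omega(Kt)$ whenever $Kt\le L$.
\end{proof}

\subsection{A Harnack inequality.}
Lemma \ref{step} needs information on small balls. The next lemma needs none, because it exploits an upper bound for the field.

\begin{lemma}\label{harnack}
There is $C_0=C_0(d)$ such that for each $\tau\in(0,1/10)$ one can find $\eta_\tau>0$ with the following property. If $u$ is stationary in $B$, $|v|\le1$ and $N_e(B)\le\eta_\tau$, then $N_e(\tau B)\le C_0N_e(B)$.
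\end{lemma}

\begin{proof}
Let $B=B(0,1)$ and $e=e_d$, and write $x=(x',x_d)$, $v=(v',v_d)$ and $\eta=N_e(B)$. Set
$$
g=1-2T_{dd}=1-v_d^2+|v'|^2 .
$$
Since $|v|\le1$, we have $1-v_d^2\le g\le2(1-v_d^2)$ and $2|v'|^2\le g$. From $\dv T=0$ we get $\partial_d^2T_{dd}=\sum_{i,j<d}\partial_i\partial_jT_{ij}$, which can be rewritten as
\begin{equation}\label{eqg}
\Delta g=2\sum_{i,j<d}\partial_i\partial_j\big(|v'|^2\delta_{ij}-v_iv_j\big).
\end{equation}
Let $\varphi(x')\ge0$ be smooth, supported in $\{|x'|<1/2\}$ and equal to $1$ for $|x'|\le1/4$. By \eqref{eqg}, the function $G(t)=\int g(x',t)\varphi(x')\,dx'$ and its second derivative have norm at most $C\eta$ in $L^1(-\frac12,\frac12)$. Consequently
\begin{equation}\label{slices}
\int_{|x'|<1/4}g(x',t)\,dx'\le C\eta\qquad\text{for almost every }|t|<1/2 .
\end{equation}

Consider a sequence $u_k$ with $0<\eta_k\to0$. We may assume that it converges to a flat function, with $s$ and $P$ as in the proof of Lemma \ref{step}. On compact subsets of $B\setminus P$ the functions $(1-sv_{k,d})/\eta_k$ and $w_k=v_k'/\sqrt{\eta_k}$ are eventually harmonic. They are bounded in $L^1$ and in $L^2$, respectively. So, along a subsequence, $w_k\to w$ and $g_k/\eta_k\to\tilde g$ locally uniformly in $B\setminus P$. By \eqref{slices}, $g_k/\eta_k$ and $w_k\otimes w_k$ also converge in $L^1$ of the cylinder $\{|x'|<1/4,\ |x_d|<1/2\}$. Thus \eqref{eqg} holds there with $\tilde g$ and $w$ in place of $g$ and $v'$.

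Off $P$ we have $\partial_dw_k=\nabla'v_{k,d}/\sqrt{\eta_k}\to0$. Hence $w(\cdot,t)$ is harmonic in $x'$ for $t\ne b$, and its $L^2$ norm is bounded by \eqref{slices}. The right hand side of the equation for $\tilde g$ involves only derivatives in $x'$, so it is a function bounded by $C(d)$ for $|x'|<1/5$. As $\|\tilde g\|_{L^1}\le C(d)$, we obtain $\tilde g\le C(d)$ on $B(0,1/10)$. Therefore $\limsup N_e(\tau B)/\eta_k\le C(d)$ along the subsequence, and the lemma follows by contradiction.
\end{proof}

\subsection{Regularity where the field is almost maximal.}

\begin{lemma}\label{epsreg}
There is $\varepsilon_0=\varepsilon_0(d)>0$ such that, if $u$ is stationary in $B(0,1)$, $|v|\le1$ and $N(B(0,1))\le\varepsilon_0$, then on $B(0,1/4)$ one has $\|Q\|_{C^\alpha}\le C$ and $\tr Q\ge1/2$.
\end{lemma}

\begin{proof}
Call $B(y,\rho)$ \emph{bad} if $|y|\le3/4$, $\rho\le1/8$ and $N(B(y,\rho))\ge\varepsilon^2/32$. Suppose that $LB\subset B(0,3/4)$ has radius at most $1/8$ and that $\mathcal F(B,L)$ contains no bad ball. By \eqref{Nosc} the balls of $\mathcal F(B,\varepsilon L)$ are good, so Lemma \ref{iterate} gives
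\begin{equation}\label{decay}
\osc(B)\le CL^{-\alpha}.
\end{equation}
If $\varepsilon L<1$ this inequality is trivial.

We claim that, for $\varepsilon_0$ small, no bad ball has its center in $B(0,1/2)$. Granting this, \eqref{decay} with $L=1/(8r)$ gives $\osc(B(x,r))\le Cr^\alpha$ for $|x|<1/4$. The lemma then follows from Campanato's theorem and \eqref{Nosc}.

If the claim fails, there are $u_k$ with $N_e(B(0,1))\to0$, for a fixed $e$, each having a bad ball centered at some $z_k\in B(0,1/2)$. The radii of the bad balls of $u_k$ tend to $0$ uniformly. Choose a bad ball $B(y_k,\rho_k)$ which maximizes $\rho-|y-z_k|^2$. The maximum is positive, so $|y_k-z_k|^2\le\rho_k$. Hence every bad ball $B(y,\rho)$ satisfies
$$
\rho\le\rho_k+|y-z_k|^2-|y_k-z_k|^2\le2\rho_k+2|y-y_k|^2 .
$$
Let $\rho_k\le r\le1/8$ and $L=\frac18\min(r/\rho_k,1/r)^{1/3}$. Then $r/L>2\rho_k+2(Lr)^2$, so \eqref{decay} applies to $B(y_k,r)$ and gives
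$$
\osc(B(y_k,r))\le C\big((\rho_k/r)^\beta+r^\beta\big),\qquad\beta=\alpha/3 .
$$
Now $N_e(B)=1-Q_Be\cdot e$. Summing over dyadic radii we obtain, for $R\ge1$ and $R\rho_k\le r\le1/8$,
$$
N_e(B(y_k,R\rho_k))\le N_e(B(y_k,r))+C(R^{-\beta}+r^\beta).
$$
Let $u$ be a limit of the functions $(u_k(y_k+\rho_kx)-u_k(y_k))/\rho_k$. It is stationary in $\Rd$, $|\nabla u|\le1$, and $N(B(0,1))\ge\varepsilon^2/32$. Letting first $k\to\infty$ and then $r\to0$ we find
$$
N_e(B(0,R))\le CR^{-\beta},\qquad R\ge1 .
$$
Choose $\tau$ with $C_0\tau^\beta<1$. For $R$ large, Lemma \ref{harnack} can be iterated and gives
$$
N_e(B(0,R))\le C_0^j\,N_e(B(0,\tau^{-j}R))\le C(C_0\tau^\beta)^j\longrightarrow0 .
$$
So $N_e$ vanishes on every ball, which is a contradiction.
\end{proof}

\begin{lemma}\label{fold}
If $u$ is stationary and $Q$ is continuous and non-zero near $x_0$, then $x_0$ is regular.
\end{lemma}

\begin{proof}
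We may assume that $x_0\in\supp\mu$. Near $x_0$ write $Q=V\otimes V$ with $V$ continuous, and choose coordinates so that $V_d\ge c>0$. At a point $x\in\supp\mu$ every limit of $(u(x+rz)-u(x))/r$, as $r\to0$, is flat with gradient $\pm V(x)$. By Lemma \ref{collapse} it is not harmonic near $0$. Therefore
\begin{equation}\label{ridge}
u(x+z)=u(x)-|V(x)\cdot z|+o(|z|),\qquad x\in\supp\mu .
\end{equation}

Along a vertical segment, $u$ has a strict local maximum at each point of $\supp\mu$ and a non-zero derivative elsewhere. So it has no local minimum, and the segment contains at most one point of $\supp\mu$. In a thin vertical cylinder about $x_0$, the maximum $m(x')$ of $u(x',\cdot)$ is attained at an interior point, which must lie in $\supp\mu$. Thus, in the cylinder, $\supp\mu$ is the graph of a continuous function, with $\nabla u=V$ below it and $\nabla u=-V$ above it.

Since $|z|\le C(|z'|+|V(x)\cdot z|)$, \eqref{ridge} gives $m(x'+z')=m(x')+o(|z'|)$ at every $x'$. Hence $m$ is a constant $c$. Set $h=u-c$ below the graph and $h=c-u$ above it. Then $h$ is Lipschitz and $\nabla h=V$ almost everywhere, so $h\in C^1$. It is harmonic off the $C^1$ hypersurface $\{h=0\}$, hence harmonic, and $u=c-|h|$.
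\end{proof}

\subsection{Regularity at all points of non-zero field.}

\begin{lemma}\label{continuation}
Let $u$ be stationary in $\Rd$ with $|v|\le1$. If $v$ equals a unit vector $e$ on a non-empty open set, then $u$ is flat.
\end{lemma}

\begin{proof}
Let $D$ be a component of $\Rd\setminus\supp\mu$ on which $v=e$. We may assume that $D\ne\Rd$. Given $y\in D$, let $x$ be a nearest point of $\partial D$ and $n=(x-y)/|x-y|$. Any blow-up of $u$ at $x$ has the form $e\cdot z-w(z)$, where $w$ is Lipschitz and subharmonic and vanishes on $\{n\cdot z\le0\}$. Set
$$
m(r)=\frac1r\int_{|\omega|=1}w(r\omega)\,(n\cdot\omega)^+\,d\omega .
$$
For $\psi\in C_c^\infty(0,\infty)$, integration by parts gives
$$
\int\psi(|z|)\,(n\cdot z)^+\,d(\Delta w)=\int_0^\infty(r^{d+1}\psi')'\,m\,dr .
$$
So $r^{d+1}m'$ is non-decreasing. It tends to $0$ at the origin, because $m$ is bounded. Hence $m$ is monotone. For a blow-up of $w$ at $0$ the function $m$ is then constant, and so that blow-up is harmonic in $\{n\cdot z>0\}$. By reflection and Liouville's theorem it equals $a(n\cdot z)^+$, with $a\ge0$.

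By a diagonal argument, $e\cdot z-a(n\cdot z)^+$ is a blow-up of $u$ at $x$. Lemma \ref{collapse} gives $a>0$. Stationarity means that $T(e)n=T(e-an)n$. The components orthogonal to $n$ show that $e=\pm n$, and the component along $n$ gives $a=2\,e\cdot n$. Thus $n=e$ and $a=2$. In particular $N\le\varepsilon_0$ on some ball centered at $x$. By Lemmas \ref{epsreg} and \ref{fold} the point $x$ is regular, and by analyticity $u(x+z)=u(x)-|e\cdot z|$ for $z$ small.

Since $n=e$ for every $y$, the function $\dist(\cdot,\partial D)$ has gradient $-e$ in $D$. Hence $D$ is a half-space $\{e\cdot y<b\}$. On the other side of $\partial D$ there is a component on which $v=-e$. By the same argument it is the complementary half-space.
\end{proof}

For a locally Lipschitz $u$ set $M(x)=\lim_{r\to0}\|v\|_{L^\infty(B(x,r))}$.

\begin{lemma}\label{allpoints}
Let $u$ be stationary and locally Lipschitz. Then each point with $M(x)>0$ is regular. The matrix $Q$ has a continuous representative, and $M=(\tr Q)^{1/2}$ is subharmonic.
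\end{lemma}

\begin{proof}
Assume that $M(x_0)=1$. Take Lebesgue points $y_k\to x_0$ of $Q$ with $\tr Q(y_k)\to1$, and radii $r_k\to0$ with $|y_k-x_0|<r_k/10$. Let $u_k=u/M_k$, where $M_k=\|v\|_{L^\infty(B(x_0,\sqrt{r_k}))}\to1$. If $N(B(y_k,r_k))\le\varepsilon_0$ for $u_k$ and some large $k$, then $x_0$ is regular by Lemmas \ref{epsreg} and \ref{fold}.

Otherwise, by continuity in the radius, there are $s_k<r_k$ with $N(B(y_k,s_k))=\varepsilon_0$. Rescale these balls to $B(0,1)$ and pass to a limit. We get a stationary function in $\Rd$ with $|v|\le1$ and $N(B(0,1))=\varepsilon_0$. By the uniform bound in Lemma~\ref{epsreg}, its matrix $Q$ is continuous near $0$ and $\tr Q(0)=1$. By Lemma \ref{fold}, $Q=\nabla h\otimes\nabla h$ near $0$ with $h$ harmonic. As $|\nabla h|$ attains its maximum at $0$, $\nabla h$ is a constant unit vector. Lemma \ref{continuation} then gives $N(B(0,1))=0$, a contradiction.

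Since $M$ is upper semicontinuous, $Q$ tends to $0$ at the points where $M=0$. At those points the submean inequality for $M$ is trivial, and near the others $M=|\nabla h|$.
\end{proof}

\section{Proof of Theorem \ref{teo1} for Lipschitz functions}

In this section $u$ is stationary, locally Lipschitz and non-constant in a domain $\Omega$, and $Z=\{M=0\}$. Part (iii) and the subharmonicity in (i) are contained in Lemma~\ref{allpoints}. Off $Z$ we can write locally $Q=V\otimes V$, where $V$ is the gradient of a harmonic function and is determined up to sign. Expressions that are even in $V$ are well defined, and we extend them by $0$ to $Z$.

\subsection{The frequency of the field.}

\begin{lemma}\label{stress}
One has $|DV|\in L^2_{\rm loc}(\Omega)$ and $\Delta|V|^2=2|DV|^2$ in $\Omega$. The tensor
$$
S_{jk}=\partial_jV\cdot\partial_kV-\tfrac12|DV|^2\delta_{jk}
$$
is divergence free in $\Omega$.
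\end{lemma}

\begin{proof}
Let $F$ be smooth and convex, with $F=0$ on $[0,\delta]$ and $F'=1$ on $[2\delta,\infty)$. Then $F(|V|^2)$ is smooth in $\Omega$ and $\Delta F(|V|^2)\ge2F'(|V|^2)|DV|^2$. Testing with a cut-off and letting $\delta\to0$ gives $|DV|\in L^2_{\rm loc}$.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set $G(V)=\chi(|V|/\delta)\,V\otimes V$. This is an even function whose second derivatives are bounded independently of $\delta$. Since $V$ is harmonic, $\Delta G(V)=\sum_iD^2G(V)(\partial_iV,\partial_iV)$ in $\Omega$. By dominated convergence and the symmetry of $DV$, we find that $Q\in W^{1,2}_{\rm loc}$ and
$$
\Delta Q_{jk}=2\,\partial_jV\cdot\partial_kV\qquad\text{in }\Omega .
$$
Hence $\Delta|V|^2=2|DV|^2$ and $2S=\Delta T$. Therefore $2\dv S=\Delta\dv T=0$.
\end{proof}

Fix $x$ and denote by $\langle\cdot\rangle_r$ the mean on $\partial B(x,r)$. Set
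$$
H(x,r)=\langle|V|^2\rangle_r,\qquad D(x,r)=\frac{r^{2-d}}{H^{d-1}(\partial B(0,1))}\int_{B(x,r)}|DV|^2 .
$$
By Lemma \ref{stress}, with $\dv S=0$ tested on radial fields, we have for almost every $r$
$$
rH'=2D,\qquad D=r\langle V\cdot\partial_rV\rangle_r,\qquad D'=2r\langle|\partial_rV|^2\rangle_r .
$$
By the Cauchy--Schwarz inequality, $I=D/H$ is non-decreasing where $H>0$. If $I$ is a constant $\lambda$, then $r\partial_rQ=2\lambda Q$, so $Q$ is homogeneous of degree $2\lambda$ about $x$. Since $(\log H)'=2I/r$, the function $H$ cannot vanish for one radius and be positive for a larger one. As $\Omega$ is connected and $u$ is not constant, $H$ is always positive. Put $\lambda(x)=I(x,0^+)$.

\begin{lemma}\label{uniform}
If stationary functions with locally uniformly bounded gradients converge to $u$, then $Q_k\to Q$ locally uniformly.
\end{lemma}

\begin{proof}
We have $Q_k\to Q$ in $L^1_{\rm loc}$ by Lemma \ref{compact}. Since $M_k$ is subharmonic and $M$ is continuous, $\limsup M_k(x_k)\le M(x)$ whenever $x_k\to x$. This settles the points with $M(x)=0$. If $M(x)>0$ and $\delta$ is small, then Lemma \ref{epsreg} applies to $u_k/((1+\delta)M(x))$ on a fixed small ball about $x$, for all large $k$. So the $Q_k$ are equicontinuous near $x$.
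\end{proof}

Consider the functions
\begin{equation}\label{rescale}
u_{x,r}(z)=\frac{u(x+rz)-u(x)}{r\sqrt{H(x,r)}} .
\end{equation}
The monotonicity of $I$ and the subharmonicity of $|V|^2$ show that their gradients are locally uniformly bounded as $r\to0$. We call their limits \emph{tangents} at $x$. A tangent satisfies $H(0,t)=t^{2\lambda(x)}$, so its matrix $Q$ is non-zero and homogeneous of degree $2\lambda(x)$. If $x\in Z$, then $Q(0)=0$ by Lemma \ref{uniform}, and so $\lambda(x)>0$.

\subsection{The zero set.}

\begin{lemma}\label{zero}
The set $Z$ has dimension at most $d-2$, and $\lambda\ge1/2$ on $Z$.
\end{lemma}

\begin{proof}
Consider a locally Lipschitz stationary function in $\Rd$ whose matrix $Q\not\equiv0$ is homogeneous of degree $2\lambda>0$. Let $E$ be the subspace of translations that leave $Q$ invariant. Then $Q=0$ on $E$. We have $\dim E\le d-2$. Indeed, a harmonic gradient depending on one variable is locally constant, so otherwise $Q$ would vanish identically by continuity.

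If $y\notin E$ is a zero of $Q$, then $\lambda(y)\le\lambda$, as one sees by comparing the growth of $H(y,r)$ at infinity. By homogeneity, the matrix of any tangent at $y$ is invariant under $E+\mathbb{R}y$.

Suppose that $H^t(Z)>0$ for some $t>d-2$. At $H^t$ almost every point of $Z$, the upper density of $Z$ with respect to the Hausdorff content $H^t_\infty$ is positive. At such a point some tangent has a zero set of positive $H^t$ measure, by Lemma~\ref{uniform} and the upper semicontinuity of the content on compact sets. Since $H^t(E)=0$, we can repeat this at a zero outside $E$. Each repetition increases $\dim E$, which is impossible. This proves the first assertion.

Now start from a tangent at $x\in Z$, and take further tangents at zeros outside $E$ as long as there are any. We arrive at a matrix $Q$ of degree $2\lambda$, with $0<\lambda\le\lambda(x)$, whose zero set is $E$. If $\dim E\le d-3$, then $\Rd\setminus E$ is simply connected, so $V$ is single-valued. It extends harmonically across $E$, and hence $\lambda$ is an integer. If $\dim E=d-2$, then in polar coordinates on $E^\perp$ we have $V=r^\lambda Y(\phi)$, where $Y''=-\lambda^2Y$ and $Y$ has period $4\pi$. Hence $2\lambda$ is an integer. In both cases $\lambda\ge1/2$.
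\end{proof}

\subsection{End of the proof.}
Part (ii) is in Lemma \ref{zero}. The same lemma gives $H(x,r)\le Cr$ for $x\in Z$, locally uniformly. By subharmonicity $|V|^2\le C\dist(\cdot,Z)$ near $Z$. The interior estimate for harmonic functions then gives $|DV|\le C\dist(\cdot,Z)^{-1/2}$. So $\nabla Q$ is bounded on $K\setminus Z$ for each compact $K\subset\Omega$. As $Q$ is continuous and vanishes on $Z$, it is locally Lipschitz. This proves (i).

Since $\mu(B(x,r))\le Cr^{d-1}$ locally and $H^{d-1}(Z)=0$, we have $\mu(Z)=0$. The formula for $\mu$ in (iv) now follows from (iii).

It remains to bound the area of $\Gamma$. Fix a compact $K\subset\Omega$. For a small $r_0$, the continuous function $I(x,4r_0)$ is bounded on $K$. Hence the functions \eqref{rescale} with $x\in K$ and $r\le r_0$ are uniformly Lipschitz on $B(0,2)$, and none of their limits is constant. We claim that for each such $B=B(x,r)$ there are finitely many balls $B_i$, centered in $\overline B$ and of radii $r_i\le r/4$, with
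$$
\sum_ir_i^{d-1}\le\tfrac12r^{d-1},\qquad H^{d-1}\Big(\Gamma\cap B\setminus\bigcup_iB_i\Big)\le Cr^{d-1},
$$
where $C$ does not depend on $B$.

If not, take a sequence of balls for which the best constant tends to infinity, and a limit of the corresponding functions \eqref{rescale}. By Lemma \ref{zero}, its zeros in $\overline{B(0,1)}$ can be covered by finitely many open balls of the required sizes. By Lemma \ref{uniform}, $M_k\ge c>0$ on the rest of $\overline{B(0,1)}$. There the area of $\Gamma_k$ is at most $\mu_k(B(0,1))/(2c)$, which is bounded. This proves the claim.

Start from a small ball $B$ with $2B\subset K$, apply the claim again to each $B_i$, and continue. The points covered in every generation form a set of zero $H^{d-1}$ measure. Hence $H^{d-1}(\Gamma\cap B)\le2Cr^{d-1}$. \qed

\medskip
We record a consequence for later use.

\begin{lemma}\label{liouville}
If $u$ is stationary and locally Lipschitz in $\Rd$ and $|\nabla u(x)|=o(|x|^{1/2})$ at infinity, then $u$ is flat.
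\end{lemma}

\begin{proof}
Assume that $u$ is not constant. At a point $x\in Z$, Lemma \ref{zero} would give $H(x,R)\ge R\,H(x,1)$ for $R\ge1$. So $Z$ is empty. Then $V$ is single-valued and harmonic in $\Rd$, and it is constant by Liouville's theorem.
\end{proof}

\section{Proof of Theorem \ref{teo1} in the general case}

We must show that $(G_\gamma)$ forces $u$ to be locally Lipschitz. Lemma \ref{liouville} allows us to remove all smallness assumptions from Lemma \ref{step}.

\begin{lemma}\label{universal}
There are $\gamma_0\in(0,1)$ and $L>1$, depending only on $d$, such that if $B$ has radius $r$ and $u$ is stationary in a neighborhood of $\overline{LB}$, then
$$
\osc(B)\le\frac12\sup_{B'\subset LB}\Big(\min\Big\{\frac r{r'},\frac{r'}r\Big\}\Big)^{\gamma_0}\osc(B'),
$$
where $r'$ is the radius of $B'$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_k$ with $\gamma_0=1/k$ and $L=k$. Normalize them so that $B=B(0,1)$ and $\osc_k(B)=1$. Then
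$$
\osc_k(B')\le2\max\{r',1/r'\}^{1/k},\qquad B'\subset kB .
$$
Comparing the means on successive doubles of $B'$ we get, for fixed $R$ and large $k$,
\begin{equation}\label{amplitude}
|A_k(B')^2-A_k(B)^2|\le C_R\,(r')^{-1/2},\qquad B'\subset RB .
\end{equation}

Suppose that $A_k(B)\to\infty$ along a subsequence. By \eqref{amplitude} all balls of $\mathcal F(B,R)$ are good for $k$ large. Lemma \ref{iterate} gives $1\le3CR^{-\alpha}$, which is false for $R$ large.

So $A_k(B)$ is bounded. By \eqref{amplitude} and Lemma \ref{compact}, a subsequence converges to a stationary function in $\Rd$ with $\osc(B)=1$ and $\osc\le2$ on all balls. We show that its gradient is bounded. Then it is flat by Lemma \ref{liouville}, which contradicts $\osc(B)=1$.

The bound on $\osc$ gives $A(B'')^2\le A(B')^2+C(1+\log(r'/r''))$ for $B''\subset B'$. So there is $K_0$ such that every ball with $A^2\ge K_0$ is good. Identify $B(y,\rho)$ with the point $(y,\rho)$ of the upper half-space, endowed with the hyperbolic metric. Let $\delta(B')$ be the distance from $B'$ to the set of balls with $A^2<K_0$. For $R\ge2$ the balls of $\mathcal F(B',R)$ lie within distance $C\log R$ of $B'$. Thus Lemma \ref{iterate} yields
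$$
\osc(B')\le Ce^{-c\,\delta(B')} .
$$
In particular $\delta$ is finite, since $\osc(B)=1$.

Join any ball $B'$ to a ball with $A^2<K_0$ by a geodesic of length less than $\delta(B')+1$. Mark on it balls $B'=B_0,B_1,\dots,B_n$ at steps of length $1$, the last step being possibly shorter. Then $\delta(B_j)\ge n-j-2$, and so
$$
|A(B_j)^2-A(B_{j+1})^2|\le C\osc(CB_j)\le Ce^{-c(n-j)} .
$$
Hence $A(B')^2\le K_0+C$ for every ball, as required.
\end{proof}

Set $\gamma=\gamma_0/2$ and assume $(G_\gamma)$. Fix a ball $U$ whose closure lies in $\Omega$. By \eqref{morrey}, $\osc(B)\le Cr^{-\gamma_0}$ for all $B=B(x,r)\subset U$. For such a ball write $\rho=\dist(x,\partial U)$ and $t=r/\rho$. Given $\eta\in(0,1)$, put
$$
W(B)=\Big(\rho\,\min\{1/t,\ t/\eta^2\}\Big)^{\gamma_0}\osc(B).
$$
Then $W(B)\le C\min\{t^{-2\gamma_0},\eta^{-2\gamma_0}\}$. So $W^*=\sup_BW(B)$ is finite, and $W(B)\le C'$ when $t\ge1/(10L)$, with $C'$ independent of $\eta$.

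If $t<1/(10L)$, then $\overline{LB}\subset U$, and $|\rho'/\rho-1|\le1/10$ for each $B'\subset LB$. Lemma~\ref{universal} gives
$$
W(B)\le\tfrac12\big(\tfrac{10}9\big)^2W^*\le\tfrac23W^* .
$$
Therefore $W^*\le C'$. Letting $\eta\to0$ we obtain $\osc(B)\le C'r^{\gamma_0}\rho^{-2\gamma_0}$. By Campanato's theorem $Q$ is locally H\"older continuous in $U$. Hence $u$ is locally Lipschitz, and section 4 applies. \qed

\section{Proof and sharpness of Theorem \ref{teo2}}

Let $u=u_\mu+b\cdot x$ be stationary. From \eqref{potential} we get, for $R\ge1$,
\begin{equation}\label{meanfield}
(|\nabla u|)_{B(0,R)}\le|b|+C\,\frac{\mu(B(0,2R))}{R^{d-1}}+C\int_{1<|y|<2R}\frac{d\mu(y)}{|y|^{d-1}}+CR\int_{|y|\ge2R}\frac{d\mu(y)}{|y|^{d}} .
\end{equation}
By \eqref{growth} the right hand side is $o(R^{1/2})$. By Theorem \ref{teo1}, $u$ is locally Lipschitz and $|\nabla u|$ is subharmonic. Hence $|\nabla u(x)|=o(|x|^{1/2})$, and $u$ is flat by Lemma~\ref{liouville}. Since $\mu\ne0$, it is a multiple of surface measure on a hyperplane. \qed

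\medskip
For the sharpness, let $u$ be either function in \eqref{examples}. It is locally Lipschitz, and locally of the form $h$ or $-|h|$ outside $\{\zeta=0\}$, so it is stationary. Its Riesz measure satisfies $(G_0)$ and $\mu(B(0,R))=cR^{d-1/2}$. By \eqref{meanfield}, the gradient of the harmonic function $u-u_\mu$ is $O(|x|^{1/2})$, so $u-u_\mu$ is affine. Thus $\mu$ is reflectionless, and it is not a multiple of surface measure on a hyperplane.

\section{Differentiability and principal values}

Stationarity is a weak condition, which tests the field only in an averaged sense. Theorem \ref{teo1} turns it into a statement at every point.

\begin{corollary}
Let $\mu$ be a finite positive measure, let $h$ be harmonic in $\Omega$, and assume that $u=\Phi*\mu+h$ satisfies the hypotheses of Theorem \ref{teo1}. Then
$$
\operatorname{p.v.}\int\nabla\Phi(a-y)\,d\mu(y)=-\nabla h(a)\qquad\text{for every }a\in\Omega\cap\supp\mu .
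$$
The function $u$ is differentiable in the ordinary sense at every point of $\Omega\setminus\Gamma$, and it is differentiable in the capacity sense of \cite{CV} at no point of $\Gamma$.
\end{corollary}

\begin{proof}
Near $a\in\Gamma$ the measure has a smooth positive density on a smooth hypersurface. By the classical jump formula, the principal value plus $\nabla h(a)$ is the mean of the two one-sided limits of $\nabla u$, which is $0$. By \cite[Theorem 1]{CV}, differentiability in the capacity sense at $a$ requires $\mu(B(a,r))=o(r^{d-1})$, and this fails.

At $a\in Z$ we have $|\nabla u(x)|\le C|x-a|^{1/2}$. So $u$ is differentiable at $a$ with zero gradient, and $\mu(B(a,r))\le Cr^{d-1/2}$. The mean of $\nabla\Phi(\cdot-y)$ on $B(a,r)$ equals $\nabla\Phi(a-y)$ if $|y-a|>r$, and is $O(r^{1-d})$ otherwise. Hence
$$
\int_{|y-a|>r}\nabla\Phi(a-y)\,d\mu(y)+\nabla h(a)=(\nabla u)_{B(a,r)}+O(r^{1/2})\longrightarrow0 .
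$$
Off $\supp\mu$ the function $u$ is harmonic.
\end{proof}

\end{document}
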